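\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Or}{\mathsf O}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\Spin}{\mathsf{Spin}}
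\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Strange duality on stable curves]{Strange duality and odd orthogonal sheaves on stable curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H60, Secondary 14D23, 17B67, 81T40}

\begin{abstract}
We prove a strange duality theorem for odd orthogonal groups on all nodal curves. For odd $m\geq 3$ and odd $n$, the conformal blocks of $\so(m)$ at level $n$, with arbitrary weights, are dual to the Pfaffian theta functions of level $m$ on Faltings' stack of torsion-free orthogonal sheaves of rank $n$. Spin weights correspond to points where the quadratic form degenerates. It follows that the Verlinde formula and the Oxbury--Wilson dimension equality, proved by Mukhopadhyay and Wentworth for smooth curves, hold on this nonreduced stack for every stable curve. For smooth curves the theorem shows that their strange duality map is an isomorphism, contrary to their claim, and we locate the discrepancy. Finally, we show that the duality does not extend to all Gorenstein curves.
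\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve, and fix odd integers $m=2r+1\geq 3$ and $n=2s+1\geq 1$. If $E$ is an $\SO(m)$-bundle on $C$ and $F$ is a bundle of rank $n$ with a nondegenerate $\omega_C$-valued symmetric form, then the cohomology of $E\otimes F$ has a Pfaffian. It defines a map from the dual of the level $n$ theta functions in $E$ to the level $m$ theta functions in $F$. This is the orthogonal counterpart of the \emph{strange duality map}, which is known to be an isomorphism for vector bundles (Belkale \cite{Be1}, Marian--Oprea \cite{MO}) and for symplectic bundles (Abe \cite{Ab1}, Belkale \cite{Be3}).

The odd orthogonal case was studied by Mukhopadhyay and Wentworth \cite{MW}. They identified the theta functions for twisted spin bundles with conformal blocks, and deduced the equality of dimensions conjectured by Oxbury and Wilson. Extending \cite{Mu}, they proved the injectivity of a rank-level duality map on $\PP^1$ with two spin weights. They also asserted that the strange duality map is not an isomorphism in higher genus.

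Conformal blocks are defined for nodal curves as well, and they form vector bundles on the moduli of stable curves \cite{TUY}. On the boundary, however, the blocks of $\so(n)$ cannot serve as the dual of those of $\so(m)$: the rank-level pairing degenerates there, already in genus zero \cite{Mu}. The purpose of this paper is to show that the correct dual is a space of theta functions for orthogonal sheaves which need not be locally free. The following subsections state the results.

\subsection{Strange duality for nodal curves}
Let $\fX=(X;p_1,\dots,p_k)$ be a projective nodal curve with distinct smooth marked points and formal coordinates. An \emph{orthogonal sheaf} of rank $n$ is a torsion-free sheaf $F$, of rank $n$ on every component, with a symmetric isomorphism $F\to F^\vee:=\mathcal{H}om(F,\omega_X)$. Flat families of these form an algebraic stack $\cN_n$, studied by Faltings \cite{Fa}.

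More generally, let $I\subset\{1,\dots,k\}$ have even cardinality. We define $\cN_{n,I}$ by requiring instead that $F\to F^\vee$ have cokernel $\bigoplus_{i\in I}\cO_{p_i}$, and by choosing in each summand a vector of norm one for the residue form. This stack carries a Pfaffian line bundle $\cP$ (see Section \ref{sec:pf}).

A dominant weight of $\so(m)$ is uniquely of the form $\lambda=Y+\epsilon\varpi$. Here $Y$ is a Young diagram with at most $r$ rows, $\varpi=(\frac12,\dots,\frac12)$, and $\epsilon\in\{0,1\}$ is the \emph{type}. Weights of type $1$ are the \emph{spin weights}. The weight $\lambda$ has level $n$ exactly when the transpose $Y^T$ labels an irreducible representation $U(\lambda)$ of $\Or(n-\epsilon)$. Given $\vec\lambda=(\lambda_1,\dots,\lambda_k)$, let $I$ index the spin weights. The fiber of $F$ at $p_i$, modulo its radical, is a quadratic space of dimension $n-\epsilon_i$. So $U(\vec\lambda)=\bigotimes U(\lambda_i)$ defines a vector bundle $\cU_{\vec\lambda}$ on $\cN_{n,I}$.

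Write $\cV_{\vec\lambda}(\fX,\so(m),n)$ for the space of dual conformal blocks. It vanishes if $|I|$ is odd. Our main result is the following.

\begin{theorem}\label{main}
Let $m\geq3$ and $n\geq 1$ be odd. For every pointed nodal curve $\fX$ and all level $n$ weights $\vec\lambda$ with $|I|$ even, the strange duality map
\[
SD:\ \cV_{\vec\lambda}(\fX,\so(m),n)\otimes S_I\longrightarrow H^0\bigl(\cN_{n,I},\,\cP^{m}\otimes\cU_{\vec\lambda}\bigr)
\]
is an isomorphism. Here $S_I$ is a fixed Clifford module of dimension $2^{|I|/2}$.
\end{theorem}

\begin{remark}
The stack is not reduced in general, and its nilpotents matter. On a nodal cubic, the even part of $\cN_1$ consists of one line bundle and one sheaf that is not locally free. The latter is a double point (cf.\ Jarvis \cite{Ja}), so the total length is $3$, the number of level one weights.
\end{remark}

\subsection{The Verlinde formula on the boundary}
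Let $\sigma(0)=(n,0,\dots,0)$. For smooth curves, $\cV^*_0$ and $\cV^*_{\sigma(0)}$ are the spaces of level $n$ theta functions for spin bundles and twisted spin bundles \cite{LS}, \cite[Thm.\ 1.1]{MW}. The next statement carries the Verlinde formula and the dimension equality of \cite{MW} to all stable curves.

\begin{corollary}\label{verlinde}
Let $X$ be a stable curve of genus $g$ with a smooth point $p$. Then
\[
\cV_0(\fX,\so(m),n)\simeq H^0(\cN_n,\cP^m),\qquad \cV_{\sigma(0)}(\fX,\so(m),n)\simeq H^0(\cN_n,\cP^m\otimes\det F_p).
\]
For $m,n\geq3$ the sum of the two dimensions is symmetric in $m$ and $n$. For $m\geq5$ it equals
\[
2\bigl(4(m+n-2)^r\bigr)^{g-1}\sum_{\lambda}\prod_{\alpha>0}\Bigl(2\sin\frac{\pi(\lambda+\rho,\alpha)}{m+n-2}\Bigr)^{2-2g},
\]
where $\lambda$ runs over the level $n$ weights of $\so(m)$ of type $0$.
\end{corollary}

The duality also holds in families, so it realizes the bundles of dual conformal blocks as direct images.

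\begin{theorem}\label{families}
For a family of pointed nodal curves with coordinates over a normal variety $B$, let $\pi:\cN_{n,I}\to B$ be the relative stack. Then $SD:\cV_{\vec\lambda}\otimes S_I\to\pi_*(\cP^m\otimes\cU_{\vec\lambda})$ is an isomorphism. In particular the direct image is locally free, and its fibers are the spaces of Theorem \ref{main}.
\end{theorem}

\subsection{Smooth curves}
For a theta characteristic $\kappa$, let $\cP_\kappa$ be the corresponding Pfaffian bundle on the stack $\cM_{\SO(m)}$ of $\SO(m)$-bundles.

\begin{corollary}\label{smooth}
For every smooth curve, every $\kappa$, and all odd $m,n\geq 3$, the Pfaffian of the tensor product gives an isomorphism
$s_\kappa^*:H^0(\cM_{\SO(m)},\cP_\kappa^n)^*\to H^0(\cM_{\SO(n)},\cP_\kappa^m)$.
\end{corollary}

This agrees with the level-rank dualities predicted in physics \cite{ABHS,CHS}, and it contradicts \cite[Thm.\ 1.10]{MW}. We explain the discrepancy in Section \ref{sec:discrepancy}. The results of \cite{MW} that we use are independent of that theorem.

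\subsection{Other singularities}
The map $SD$ is defined for every reduced projective curve, and one might hope that it is always bijective. It is not.

\begin{theorem}\label{fail}
For every odd $m\geq3$ there is an integral Gorenstein curve for which $SD:\cV_0(\fX,\so(m),1)\to H^0(\cN_1,\cP^m)$ is not surjective.
\end{theorem}

We do not know whether Theorem \ref{main} holds for cusps and other simple singularities, and we do not treat even $m$ or $n$.

\subsection{Methods}
The main point is a factorization theorem on $\cN_{n,I}$ (Section \ref{sec:nodes}). We expand a theta function along the locus where the sheaf is farthest from being locally free. The coefficients are indexed by representations of orthogonal groups, and a Hecke transformation shows that only the $U(\lambda)$ occur in leading terms.

Factorization theorems on other compactifications are due to Kausz \cite{Ka} for vector bundles and to Abe \cite{Ab2} for oriented orthogonal sheaves. Degeneration was used to prove strange dualities in \cite{NT,Ab1,BP}. The use of rigidity in Lemma \ref{three} is modeled on arguments from the theory of mirror extensions \cite{Lin}.

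\section{Conformal blocks and branching rules}\label{sec:blocks}

\subsection{Weights}
Put $\fg=\so(m)$. Levels refer to the form $\frac12\operatorname{Tr}(AB)$, so level $n$ for $\so(3)$ means level $2n$ for $\mathfrak{sl}(2)$. The set $P_n(\fg)$ of level $n$ weights consists of the $\lambda=Y+\epsilon\varpi$ with $Y_1+Y_2\leq n-\epsilon$. We put $|\lambda|=|Y|$. The diagram automorphism $\sigma$ replaces $Y_1$ by $n-\epsilon-Y_1$. We write $V_\lambda\subset\cH_\lambda$ for the finite dimensional and the integrable module. All $V_\lambda$ are self-dual.

The irreducible representations $U_\mu$ of $\Or(c)$ are indexed by the diagrams $\mu$ whose first two columns have total length at most $c$. The space $U_\mu$ is the traceless part of the Schur power $\Sch_\mu\C^c$, and for all other diagrams the traceless part vanishes. Thus the $U(\lambda)=U_{Y^T}$, for $\lambda$ of type $\epsilon$, are exactly the representations $U_\mu$ of $\Or(n-\epsilon)$ with $\mu_1\leq r$. We have $U(\sigma\lambda)=U(\lambda)\otimes\det$. For $n\geq3$, the restriction of $U(\lambda)$ to $\SO(n-\epsilon)$ is irreducible if $\sigma\lambda\neq\lambda$, and has two summands otherwise.

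\subsection{Basic properties}\label{sec:basic}
Suppose that every component of $X$ contains a marked point, so that $X\setminus\{p_i\}=\Spec R$. Then $\cV_{\vec\lambda}(\fX)$ is the space of coinvariants of $\fg\otimes R$ in $\cH_{\vec\lambda}=\bigotimes\cH_{\lambda_i}$. We use the following facts.

\begin{itemize}
\item (\textsc{Families} \cite{TUY}) These spaces do not change when points of weight $0$ are added. They form vector bundles in families of nodal curves, with a flat projective connection over the smooth curves.

\item (\textsc{Factorization} \cite{TUY}) Let $\widetilde\fX$ be the normalization, with the two preimages $x_1,x_2$ of each node $x$ marked. Let $\gamma_\nu\in V_\nu\otimes V_\nu$ be the invariant vector. The maps $v\mapsto v\otimes\bigotimes_x\gamma_{\nu_x}$ induce an isomorphism
\begin{equation}\label{fact}
\cV_{\vec\lambda}(\fX)\simeq\bigoplus_{\vec\nu}\cV_{\vec\lambda,\vec\nu,\vec\nu}(\widetilde\fX),\qquad \nu_x\in P_n(\fg).
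\end{equation}
For the smoothing $z_1z_2=t$ of one node, the dual of \eqref{fact} extends to a sewing isomorphism $\bigoplus s_\nu$ over $\C[[t]]$. Up to a power of $t$, each $s_\nu$ takes values in flat sections.

\item (\textsc{Rigidity} \cite{BK,DW}) In genus zero these data make the integrable modules a rigid braided tensor category. The space $\cV^*_{\vec\lambda}(\PP^1)$ is $\Hom(\lambda_1\otimes\dots\otimes\lambda_k,\mathbf 1)$, sewing is composition, and parallel transport gives the associativity.

\item (\textsc{Diagram automorphisms} \cite[Lemma 4.5]{MW}) On a connected curve, $N(\vec\lambda)=\dim\cV_{\vec\lambda}$ is unchanged if $\sigma$ is applied at an even number of points.
\end{itemize}

\subsection{The conformal embedding}\label{sec:branch}
Let $n\geq3$, and let $\cH_{[\lambda]}$ be the sum of the modules in the $\sigma$-orbit $[\lambda]$. The branching rules for $\so(m)\oplus\so(n)\subset\so(mn)$ are as follows (Hasegawa \cite{Ha}; see also \cite{CKMP}). There is a bijection $[\lambda]\mapsto[\lambda']$, preserving types, between the orbits in $P_n(\so(m))$ and those in $P_m(\so(n))$. The three level one modules decompose as
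\begin{equation}\label{branch}
\cH_0\oplus\cH_{\omega_1}=\bigoplus_{\text{type }0}\cH_{[\lambda]}\otimes\cH_{[\lambda']},\qquad
\cH_\varpi=\bigoplus_{\text{type }1}\cH_{[\lambda]}\otimes\cH_{[\lambda']}.
\end{equation}
Orbits of type $0$ have two elements. In type $1$, exactly one of $[\lambda]$ and $[\lambda']$ has two elements. The summand $\cH_0\otimes\cH_0$ lies in $\cH_0$, and $\cH_{\sigma(0)}\otimes\cH_0$ lies in $\cH_{\omega_1}$.

Restriction to summands defines a map $\alpha$ from level one blocks of $\so(mn)$ to products of blocks of $\so(m)$ and $\so(n)$. It is projectively flat \cite{NT,Be2}. By Boysal--Pauly \cite{BP} (see also \cite[Sec.\ 9]{MW}), it is compatible with sewing:
\begin{equation}\label{sew}
\alpha\circ s_\Lambda=\sum_{\cH_\nu\otimes\cH_{\nu'}\subset\cH_\Lambda}t^{e(\nu,\nu')}\,(s_\nu\otimes s_{\nu'})\circ\alpha_{\nu,\nu'}.
\end{equation}
Here the $e(\nu,\nu')$ are integers, and $\alpha_{\nu,\nu'}$ is the restriction map on the normalization.

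\section{Fock spaces and the strange duality map}\label{sec:fock}

In this section $X$ is any reduced projective curve with a marked point on every component.

\subsection{The Pfaffian bundle}\label{sec:pf}
Put $c_i=n-\epsilon_i$ and $K_i=\C((z_i))$. Let $H_i$ be the $K_i$-vector space with orthogonal basis $e_1,\dots,e_n$, where
\[
(e_a,e_a)=dz_i\quad(a\leq c_i),\qquad (e_n,e_n)=dz_i/z_i\quad\text{if }i\in I.
\]
Let $L_i$ be the $\C[[z_i]]$-span of $e_1,\dots,e_{n-1},z_i^{\epsilon_i}e_n$. The sum of the residues makes $H=\bigoplus H_i$ a quadratic space over $\C$. The subspace $L=\bigoplus L_i$ is isotropic, and $L^\perp/L=\C^I$.

Let $\Or(H)$ be the product of the groups of $K_i$-linear isometries of the $H_i$. Let $G\subset\Or(H)$ be the subgroup that preserves $L$ and acts trivially on $L^\perp/L$. It is an extension of $\prod\Or(c_i)$ by a pro-unipotent group $G_+$.

Isometries $\widehat F_{p_i}\simeq L_i$ respecting the unit vectors form a $G$-torsor $Z\to\cN_{n,I}$. By formal gluing, a point of $Z$ is an orthogonal sheaf $W$ on $\Spec R$ with isometries $W\otimes_RK_i\simeq H_i$. Hence $\Or(H)$ acts on $Z$. By Serre duality $W$ is a Lagrangian subspace of $H$.

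Let $S$ be the spin module of $L^\perp/L$, and let $\F=Cl(H)\otimes_{Cl(L^\perp)}S$ be the Fock space. The group $G$ acts linearly on $\F$, and $\Or(H)$ acts projectively. The quotients
\[
\cP_W=\F/W\F
\]
form a $G$-equivariant line bundle on $Z$, which descends to $\cN_{n,I}$. This is the standard construction of the Pfaffian bundle \cite[Sec.\ 4]{BD}. If $I=\emptyset$, the image of the vacuum vector is the Pfaffian section.

\subsection{Highest weight vectors}
The Fock space of $H\otimes\C^m$ is the graded tensor power $\F_m=\F^{\otimes m}$. Its quotient by $W\otimes\C^m$ is $\cP_W^m$, and we write $\Psi_W:\F_m\to\cP_W^m$ for the quotient map.

At each marked point $\widehat\fg$ acts integrably on $\F_m$ at level $n$, commuting with $\Or(H)$. The Lie algebra $\fg\otimes R$ preserves $W\otimes\C^m$. Being perfect, it acts by zero on the line $\cP^m_W$, and this remains true over any base. We obtain a map
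\begin{equation}\label{theta}
\theta:(\F_m)_{\fg\otimes R}\longrightarrow H^0(Z,\cP^m).
\end{equation}

As a vector space, $\F_m$ is the product of $S^{\otimes m}$ with the exterior algebra on the spaces $z_i^{-j}e_a\otimes\C^m$, $j\geq1$. Since $m$ is odd, we have $S^{\otimes m}=S_I\otimes\bigotimes_{i\in I}V_\varpi$ with $\dim S_I=2^{|I|/2}$. Fix one marked point and drop its index. The skew Cauchy formula gives
\begin{equation}\label{cauchy}
\textstyle\bigwedge(z^{-1}\C^c\otimes\C^m)\otimes V_{\epsilon\varpi}=\bigoplus_Y\Sch_{Y^T}\C^c\otimes\Sch_Y\C^m\otimes V_{\epsilon\varpi}.
\end{equation}

\begin{lemma}\label{top}
Let $\lambda=Y+\epsilon\varpi\in P_n(\fg)$.
\begin{enumerate}
\item The subspace $U(\lambda)\otimes\Sch_Y\C^m\otimes V_{\epsilon\varpi}$ is killed by $\fg\otimes z\C[[z]]$.
\item $V_\lambda$ occurs once in $\Sch_Y\C^m\otimes V_{\epsilon\varpi}$, and every other constituent $V_\nu$ has $|\nu|<|\lambda|$.
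\item $U(\lambda)\otimes V_\lambda$ is fixed by $G_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
On \eqref{cauchy}, $\fg\otimes z$ acts by contracting two $\C^c$ indices, and higher modes act by zero. This gives (1).

The weights of $\Sch_Y\C^m\otimes V_{\epsilon\varpi}$ have coordinate sum at most $|Y|+\epsilon r/2$. Those attaining the bound span an irreducible $\mathfrak{gl}(r)$-module of highest weight $\lambda$. This gives (2).

For (3), give $z^{-j}e_a$ degree $j-\frac12$ if $a\leq c$, and degree $j$ otherwise. Each such generator has degree at least $\frac12$ and adds at most $1$ to the coordinate sum. So $V_\lambda$ does not occur in degree less than $|Y|/2$. The Lie algebra of $G_+$ commutes with $\fg$ and lowers the degree, and (3) follows.
\end{proof}

The lemma provides a submodule $\cH_{\vec\lambda}\otimes S_I\otimes U(\vec\lambda)\subset\F_m$, on which $G$ acts through the last factor. Restricting \eqref{theta}, we define
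\[
SD:\cV_{\vec\lambda}\otimes S_I\longrightarrow\Hom_G\bigl(U(\vec\lambda),H^0(Z,\cP^m)\bigr)=H^0(\cN_{n,I},\cP^m\otimes\cU_{\vec\lambda}).
\]
The construction works in families of curves and commutes with base change.

For $i\in I$, let $\tau_i\in\Or(H_i)$ be the reflection in $e_n$. It normalizes $G$ and changes the sign of the $i$-th unit vector.

\begin{lemma}\label{tau}
The lifts of the $\tau_i$ to $\F_m$ and to $\cP^m$ anticommute in pairs. They act on $\cH_{\vec\lambda}\otimes S_I\otimes U(\vec\lambda)$ through $S_I$, where they generate $\End S_I$.
\end{lemma}

\begin{proof}
On $S$ the lifts implement the coordinate reflections of $\C^I$, so they anticommute. Since $m$ is odd, they also anticommute on $\F_m$ and $\cP^m$. They commute with $\widehat\fg$ and with the generators occurring in \eqref{cauchy}, so they act through $S_I$. Finally, $|I|$ anticommuting involutions of a space of dimension $2^{|I|/2}$ generate all its endomorphisms.
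\end{proof}

\subsection{Gluing}
Let $X'\to X$ be the normalization at finitely many unmarked points $x$. Mark their preimages, and attach to them a quadratic space $H'$ as above. Write $Z'$, $\theta'$ for the objects belonging to $X'$ and $H\oplus H'$.

Let $\Lambda\subset H'$ be a family of Lagrangian lattices that are stable under the rings $\widehat\cO_{X,x}$. Let $\xi$ generate the line killed by $\Lambda$ in the Fock space of $H'$. For $W'\in Z'$, put
\[
W=\{w\in W'\mid\text{the expansion of $w$ in $H'$ lies in }\Lambda\}.
\]

\begin{lemma}\label{glue}
$W$ is a family of points of $Z$, and $v\mapsto v\otimes\xi$ induces an isomorphism $\cP_W\simeq\cP_{W'}$. Under it,
$\theta(v)(W)=\theta'(v\otimes\xi^{\otimes m})(W')$.
\end{lemma}

\begin{proof}
As $\Spec R$ is affine, the map $W'\to H'/\Lambda$ is onto. So $W$ is flat, and its completion at the points $x$ is $\Lambda$. The $\omega_X$-dual of a lattice is its orthogonal for the residue form, so $W$ is self-dual.

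If $w\in W$, then $wv\otimes\xi=w(v\otimes\xi)$, and the map of lines is well defined. The Fock space of $H'$ is generated from $\xi$ by a complement of $\Lambda$. Modulo $W'+\Lambda$, each vector of this complement can be replaced by a vector of $H$. So the map is surjective, hence an isomorphism.
\end{proof}

Taking $x$ smooth and $\Lambda$ the standard lattice, we see that $SD$ does not change when a point of weight $0$ is added. We add such points whenever convenient. In particular $SD$ is defined for all pointed curves.

\section{Factorization of Pfaffian theta functions}\label{sec:nodes}

Now let $X$ be nodal, and write $\cN=\cN_{n,I}$. This section proves the following.

\begin{proposition}\label{reduction}
If $SD$ is injective (resp.\ bijective) for $\widetilde\fX$ and the weights $(\vec\lambda,\vec\nu,\vec\nu)$, for all $\vec\nu$, then it is injective (resp.\ bijective) for $\fX$ and $\vec\lambda$.
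\end{proposition}

\subsection{The local model}
Let $\cO=\C[[z_1,z_2]]/(z_1z_2)$, with normalization $\widetilde\cO$. We recall the results of Faltings \cite[Sec.\ 3]{Fa}. At a node, an orthogonal sheaf is formally isomorphic to $\cO^{n-c}\oplus\widetilde\cO^{c}$. The \emph{defect} $c$ determines it up to isometry. Its miniversal deformation over $z_1z_2=t$ has the base
\[
\mathbb M_c=\{(A,t)\mid A\text{ a $c\times c$ matrix},\ AA^T=A^TA=-t\}.
\]
The deformed module is the sum of a free module and the module with generators $u_a,v_b$ and relations
\begin{equation}\label{rel}
z_2u_a=\sum_bA_{ab}v_b,\qquad z_1v_b=-\sum_aA_{ab}u_a.
\end{equation}
On a curve there is no obstruction to globalizing local deformations. So the stack is formally a product of these models and a smooth factor. Let $M_c$ be the scheme-theoretic fiber of $\mathbb M_c$ at $t=0$.

\begin{lemma}\label{monoid}
The ring $\C[\mathbb M_c]$ is free over $\C[t]$. As a module for $\Or(c)\times\Or(c)$, we have $\C[M_c]=\bigoplus_\mu U_\mu\otimes U_\mu$. The summand indexed by $\mu$ has degree $|\mu|$, and consists of the matrix coefficients of $\Sch_\mu(A)$ between traceless tensors.
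\end{lemma}

\begin{proof}
Polynomials of degree $d$ in $A$ are spanned by the coefficients $\langle u,A^{\otimes d}u'\rangle$. Every tensor is the sum of a traceless tensor and of tensors containing the quadratic form as a factor. By the equations, the latter contribute $t$ times a polynomial of degree $d-2$. So the stated coefficients span $\C[\mathbb M_c]$ over $\C[t]$. Substitute $A=yg$ and $t=-y^2$, with $g\in\Or(c)$. The Peter--Weyl theorem then shows that they are independent over $\C[t]$.
\end{proof}

We draw three consequences. First, the relative stack is flat over the base of any family of nodal curves. Second, the strata of $\cN$ given by the defects are smooth, and the graded pieces of the powers of their ideals are vector bundles. Third, a point $A\in M_c$ has defect $c-2\operatorname{rank}A$, so the parity of the defect is locally constant.

Hence $\cN$ is a disjoint union of open substacks $\cN^{\vec\epsilon}$, with $\epsilon_x\in\{0,1\}$, on which the defect at $x$ is congruent to $c_x:=n-\epsilon_x$ modulo $2$. Let $\cD\subset\cN^{\vec\epsilon}$ be the closed stratum where each defect equals $c_x$, and let $\cI$ be its ideal.

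\subsection{An explicit family}
Fix $\vec\epsilon$, and give both preimages of the node $x$ the type $\epsilon_x$. Denote the bases of $H_{x_1}$ and $H_{x_2}$ by $e_a$ and $f_a$. Let $\Lambda_0=L_{x_1}\oplus L_{x_2}$, enlarged by the vector $e_n+\sqrt{-1}f_n$ if $\epsilon_x=1$. Let $\xi_0$ be its pure spinor.

For $A\in M_{c_x}$, viewed as a tensor $\sum A_{ab}e_a\otimes f_b$, put
\[
\xi_A=\exp\Bigl(-\sum_{a,b}A_{ab}\,(z_1^{-1}e_a)(z_2^{-1}f_b)\Bigr)\xi_0 .
\]
The annihilator $\Lambda_A$ of $\xi_A$ is obtained from $\Lambda_0$ by replacing the basis vectors $e_a,f_b$, for $a,b\leq c_x$, with
\[
u_a=e_a+\sum_bA_{ab}z_2^{-1}f_b,\qquad v_b=f_b-\sum_aA_{ab}z_1^{-1}e_a .
\]
Because $AA^T=A^TA=0$, these vectors satisfy \eqref{rel}. Thus $\Lambda_A$ is an $\cO$-module, and it is Faltings' miniversal family.

Let $\widetilde Z\to\widetilde\cN$ be the objects attached to $\widetilde\fX$ with these types, and put $M=\prod_xM_{c_x}$. Lemma \ref{glue} gives a morphism
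\[
\phi:\widetilde Z\times M\longrightarrow Z,
\]
and identifies $\phi^*\cP$ with the Pfaffian bundle of $\widetilde Z$. Since the defect determines the local isometry class, every point of $\cN^{\vec\epsilon}$ comes from a point of $\widetilde Z\times M$. By Lemma \ref{monoid} we have a multiplicity free decomposition
\begin{equation}\label{CM}
\C[M]=\bigoplus_{\vec\mu}Q_{\vec\mu},\qquad Q_{\vec\mu}=\bigotimes_xU_{\mu_x}\otimes U_{\mu_x}.
\end{equation}

\subsection{Injectivity}
Let $v\in\cV_{\vec\lambda}(\fX)\otimes S_I$ be nonzero, with components $v_{\vec\nu}$ in \eqref{fact}. Choose $\vec\nu$ such that $v_{\vec\nu}\neq0$ and $\sum|\nu_x|$ is minimal. Write $\nu_x=Y_x+\epsilon_x\varpi$ and $\mu_x=Y_x^T$, and use the family $\phi$ for this $\vec\epsilon$. By Lemma \ref{glue}, the section $\phi^*SD(v)$ is computed on $\widetilde\fX$ from the vector $v\otimes\xi_A^{\otimes m}$.

At one node, the terms of the exponential in $\xi_A^{\otimes m}$ are, up to sign, the exterior powers of $A\otimes1_m$. By \eqref{cauchy} these are the tensors $\Sch_{Y^T}(A)\otimes\mathrm{id}_{\Sch_Y\C^m}$. The vector $\xi_0^{\otimes m}$ is invariant under the diagonal $\fg$, so it has the form $\gamma_{\epsilon\varpi}\otimes y$ with $y\neq0$ in the Clifford factor.

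Therefore the coefficient of $Q_{\vec\mu}$ in $\xi_A^{\otimes m}$ is given at each node by $y$ and the identity tensor of $\Sch_{Y_x}\C^m\otimes V_{\epsilon_x\varpi}$. This tensor is a sum of vectors $\gamma_\eta$, one for each constituent $V_\eta$. By Lemma \ref{top}(1), each of these lies at the top of a copy of $\cH_\eta\otimes\cH_\eta$. By Lemma \ref{top}(2), $\eta=\nu_x$ occurs once, and the other $\eta$ have $|\eta|<|\nu_x|$.

By minimality, all terms with $\vec\eta\neq\vec\nu$ vanish in the coinvariants on $\widetilde\fX$. The coefficient of $Q_{\vec\mu}$ in $\phi^*SD(v)$ is thus a nonzero multiple of $SD(v_{\vec\nu}\otimes y)$. By hypothesis it is not zero. This proves the first assertion of Proposition \ref{reduction}.

\subsection{The upper bound}
Assume now that $SD$ is bijective on $\widetilde\fX$. Filter $H^0(\cN^{\vec\epsilon},\cP^m\otimes\cU_{\vec\lambda})$ by the order of vanishing along $\cD$. We bound its dimension in three steps.

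\subsubsection*{Step I: the filtration is separated}
Let $\vartheta$ be a section with nonzero germ at a point $F$. Let $T$ be the connected component through $F$ of its stratum. By Krull's intersection theorem $\vartheta$ has finite order along $T$. Its leading term is a nonzero section of a vector bundle on the smooth connected stack $T$. So the support of $\vartheta$ contains $T$, and hence its closure.

Write $F=\phi(\widetilde W,A)$. The points $\phi(\widetilde W,aA)$ lie in $T$ for $a\neq0$ and in $\cD$ for $a=0$. So $\vartheta$ has a nonzero germ at a point of $\cD$, and it has finite order along $\cD$.

\subsubsection*{Step II: the leading terms}
Suppose that $\vartheta$ vanishes to order $d$ along $\cD$. Then $\phi^*\vartheta$ has no terms of degree less than $d$ in $A$. By miniversality, $\phi$ identifies the pull-back of $\cI^d/\cI^{d+1}$ to $\widetilde Z$ with the trivial bundle of fiber $\C[M]_d$.

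A change of framing at $x_1,x_2$ is an automorphism of $\Lambda_0$. It acts on $\cI/\cI^2$ through the tangent space $\C^{c_x}\otimes\C^{c_x}$ of the local deformation functor. This space is zero or irreducible under $\Or(c_x)^2$, so the unipotent radical acts trivially. Hence the leading term of $\vartheta$ determines, and is determined by, sections
\[
\vartheta_{\vec\mu}\in H^0(\widetilde\cN,\cP^m\otimes\cU_{\vec\lambda}\otimes Q_{\vec\mu}),\qquad \textstyle\sum|\mu_x|=d,
\]
where $Q_{\vec\mu}$ now denotes the associated bundle.

\begin{lemma}\label{hecke}
If $\vartheta_{\vec\mu}\neq0$, then every $\mu_x$ has at most $r$ columns.
\end{lemma}

\begin{proof}
Suppose that $\mu=\mu_x$ has $\mu_1>r$. Then $\mu_1\geq2$, so $c=c_x\geq2$. Split off hyperbolic planes with bases $e_\pm$ and $f_\pm$. Consider
\[
A=a\,e_+\otimes f_++A',\qquad A^\flat=b\,e_-\otimes f_-+A',\qquad b=-1/a,
\]
with $A'$ the universal point of the scheme $M_{c-2}$. We include the matrices at the other nodes in $A'$.

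Let $h$ be the isometry $e_\pm\mapsto z_1^{\mp1}e_\pm$, $f_\pm\mapsto z_2^{\mp1}f_\pm$. It sends the vectors $e_++bz_2^{-1}f_-$ and $f_+-bz_1^{-1}e_-$ of $\Lambda_{A^\flat}$ to multiples of the vectors $f_--az_1^{-1}e_+$ and $e_-+az_2^{-1}f_+$ of $\Lambda_A$. It follows that $h\Lambda_{A^\flat}=\Lambda_A$. The spinors $\xi_A$ and $h\xi_{A^\flat}$ are therefore proportional. They have degree one in $a$ and in $b$, respectively, and nonzero constant terms. So $h\xi_{A^\flat}$ is a constant times $a^{-1}\xi_A$. Up to an identification of fibers that is independent of $a$ and $A'$, we get
\[
\phi^*\vartheta(h^{-1}\widetilde W,A^\flat)=a^{-m}\,\phi^*\vartheta(\widetilde W,A).
\]
A term $a^jq(A')$ of total degree $d$ in $\phi^*\vartheta(\widetilde W,A)$ produces the term $\pm b^{m-j}q(A')$ on the left. The left side has no terms of degree less than $d$. Hence $m-j\geq j$, that is, $j\leq r$.

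Consider the span in $\C[M]_d$ of the coordinates of the degree $d$ parts of $\phi^*\vartheta(\widetilde W,\cdot)$, for all $\widetilde W$. It is stable under $\prod\Or(c_x)^2$, so by \eqref{CM} it contains all of $Q_{\vec\mu}$. It remains to find an element of $U_\mu\otimes U_\mu$ whose restriction has degree $\mu_1$ in $a$.

Let $\bar\mu$ be $\mu$ without its first row. Its first two columns have total length at most $c-2$. The part of $\Sch_\mu(\C e_-\oplus\C^{c-2})$ of degree $\mu_1$ in $e_-$ is $\Sch_{\bar\mu}\C^{c-2}$, and its subspace $U_{\bar\mu}$ consists of traceless tensors. The same holds with $f_-$. The corresponding coefficients of $\Sch_\mu(A)$ equal $a^{\mu_1}$ times the coefficients of $\Sch_{\bar\mu}(A')$ on $U_{\bar\mu}$. These are nonzero in $\C[M_{c-2}]$ by Lemma \ref{monoid}. This contradicts $j\leq r$.
\end{proof}

\subsubsection*{Step III: the count}
By the lemma, only the bundles $Q_{\vec\mu}=\cU_{\vec\nu,\vec\nu}$ occur, with $\nu_x\in P_n(\fg)$ of type $\epsilon_x$. Put $e=\sum\epsilon_x$. By hypothesis,
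\begin{equation}\label{piece}
h^0(\widetilde\cN,\cP^m\otimes\cU_{\vec\lambda,\vec\nu,\vec\nu})=2^{|I|/2+e}\dim\cV_{\vec\lambda,\vec\nu,\vec\nu}(\widetilde\fX).
\end{equation}
If $\epsilon_x=1$, then $\tau_{x_1}\tau_{x_2}$ preserves every $\Lambda_A$. Its lift that fixes $\xi_0$ therefore fixes $\phi^*\vartheta$. So the leading terms lie in one joint eigenspace of these $e$ commuting involutions.

By Lemma \ref{tau}, $\tau_{x_1}$ anticommutes with the involution belonging to $x$ and commutes with the others. The $2^e$ joint eigenspaces in \eqref{piece} thus have equal dimension. Summing over $\vec\nu$ and $\vec\epsilon$ and using \eqref{fact}, we find
\[
h^0(\cN,\cP^m\otimes\cU_{\vec\lambda})\leq2^{|I|/2}\dim\cV_{\vec\lambda}(\fX).
\]
Together with injectivity, this completes the proof of Proposition \ref{reduction}.

\section{Rank-level duality on smooth curves}\label{sec:smooth}

Let $X=C$ be smooth. If some connected component has an odd number of spin weights, both sides of $SD$ vanish, the stack being empty for reasons of degree. Otherwise $SD$ is a tensor product over the components. So we assume that $C$ is connected and, after adding points, that $\fX$ is stable.

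\subsection{Level one}
Write $Z_1$ for $Z$ in rank one. It parametrizes framed square roots of $\omega_C(-\sum_{i\in I}p_i)$, and consists of $2^{2g+k-1}$ reduced points.

\begin{lemma}\label{one}
If $n=1$, the functionals $\Psi_\kappa$, $\kappa\in Z_1$, form a basis of the $\fg\otimes R$-invariants in $\F_m^*$. Hence Theorem \ref{main} holds for $C$.
\end{lemma}

\begin{proof}
The module $\F_m$ is the product of $S_I$, of $\cH_\varpi$ at each point of $I$, and of the sum of the other two level one modules at each remaining point. By the Verlinde formula the invariants have dimension
\[
2^{|I|/2}\cdot2\cdot4^{g-1}\,2^{k-|I|}\,2^{|I|/2}=2^{2g+k-1}.
\]
Two distinct points of $Z_1$ give Lagrangians with zero intersection, since a common nonzero vector would define an isometry compatible with the framings.

It remains to see that pure spinors $\Psi_j\in\F_m^*$ are independent if their annihilators $W_j$ have pairwise finite dimensional intersections. Take a shortest relation among spinors of this kind, and compose it with some $w\in W_1\setminus W_2$. The first term disappears and the second does not. Each surviving term is pure, with annihilator $(W_j\cap w^\perp)+\C w$. This is a shorter relation of the same kind, a contradiction.

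Thus $\theta$ is bijective, and the maps $SD$ are its $G$-isotypic components.
\end{proof}

From now on $n\geq3$. Since $n$ is odd, each $H_i$ is isometric to the product of its rank one analogue with $\C^n$. Every $W\in Z$ is then uniquely $\kappa\otimes E$, where $\kappa=\det W\otimes\omega^{-s}$. So
\begin{equation}\label{product}
Z=Z_1\times\widehat\cM,
\end{equation}
where $\widehat\cM$ parametrizes $\SO(n)$-bundles on $C$ that are formally trivialized at the $p_i$. Such bundles are trivial on $\Spec R$. Hence every $W$ is an $\Or(H)$-translate of some $\kappa\otimes\C^n$. By Lemma \ref{one} for $\so(mn)$, the functionals $\Psi_{\kappa\otimes\C^n}$ span the level one blocks of $\so(mn)$ on $\F_m$.

\subsection{Injectivity}
Let $\cS_{\vec\lambda}\subset\cV^*_{\vec\lambda}$ be the span of the pull-backs of level one blocks of $\so(mn)$ under all $\widehat\fg$-linear maps from $\cH_{\vec\lambda}$ to products of level one modules. Since $\alpha$ is projectively flat, $\cS_{\vec\lambda}$ is a subbundle preserved by the connection.

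\begin{lemma}\label{kernel}
The kernel of $SD$ is $\cS_{\vec\lambda}^\perp\otimes S_I$.
\end{lemma}

\begin{proof}
The kernel of $\theta$ is the common kernel of the $\Psi_W$, and it is stable under $\Or(H)$. By Lemma \ref{tau}, the kernel of $SD$ has the form $K\otimes S_I$.

Let $B$ be the space of $\widehat\fg$-linear maps $\cH_{\vec\lambda}\to\F_m$. We claim that $B$ is spanned by the $\Or(H)$-translates of $S_I\otimes U(\vec\lambda)$. By \eqref{branch}, $B$ consists of $2^{|I|/2}$ copies of $\bigotimes\cH_{[\lambda_i']}$. The identity component $G^0$ of $G$ is a product of parahoric subgroups. So the $G_+$-invariants of each irreducible summand of $B$ form an irreducible $G^0$-module.

Let $f$ be the number of $\lambda_i$ fixed by $\sigma$. The $G^0$-module $S_I\otimes U(\vec\lambda)$ has length $2^{|I|/2+f}$. But $f$ is also the number of $i\in I$ for which $[\lambda_i']$ has two elements. So this subspace generates all the summands of $B$ that have a certain fixed weight in $[\lambda_i']$ for each $i\notin I$. The loop $\operatorname{diag}(z_i,1,\dots,1,z_i^{-1})$, written in a hyperbolic basis, induces $\sigma$ at $p_i$ and exchanges the two weights. This proves the claim.

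Therefore $v\in K$ if and only if $\Psi_W(\iota v)=0$ for all $W\in Z$ and $\iota\in B$. It suffices to take $W=\kappa\otimes\C^n$, and so $K=\cS_{\vec\lambda}^\perp$.
\end{proof}

\begin{lemma}\label{three}
On $\PP^1$ with three marked points, $\cS_{\lambda,\mu,\nu}=\cV^*_{\lambda,\mu,\nu}$.
\end{lemma}

\begin{proof}
Consider four points with weights $(\lambda,\mu,\mu,\lambda)$. Let $\Phi$ be the flat section obtained by sewing through the weight $0$ when the two middle points collide.

We claim that $\Phi$ lies in $\cS$. Choose summands $\cH_\lambda\otimes\cH_{\lambda'}$ and $\cH_\mu\otimes\cH_{\mu'}$ of level one modules. Sew the two-point blocks of these level one modules through $\Lambda=0$. Apply \eqref{sew}, and take the coefficient of the $\so(n)$ block with $\nu'=0$. Only $\nu=0$ contributes. Its contribution is not zero, because a two-point block restricts nondegenerately to each summand. This proves the claim.

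Now let the first two points collide. By \eqref{sew}, every section of $\cS$ has its sewing components in $\bigoplus_\nu\cS_{\lambda,\mu,\nu}\otimes\cS_{\nu,\mu,\lambda}$. On the other hand, $\Phi$ is the evaluation map of the object $\lambda\otimes\mu$. By rigidity, its component in $\cV^*_{\lambda,\mu,\nu}\otimes\cV^*_{\nu,\mu,\lambda}$ is a nondegenerate tensor for each $\nu$. The lemma follows.
\end{proof}

\begin{proposition}\label{inj}
$SD$ is injective for every smooth pointed curve.
\end{proposition}

\begin{proof}
Take a stable $k$-pointed curve of genus $g$ whose normalization consists of three-pointed lines. By Lemmas \ref{kernel} and \ref{three} and Proposition \ref{reduction}, $SD$ is injective for this curve.

Smooth it over the local ring of a point on a smooth curve. Suppose that the kernel on the generic fiber is not zero. Then it contains a section $v$ of $\cV_{\vec\lambda}\otimes S_I$ that is regular and nonzero at the closed point. The stack is flat over the base by Lemma \ref{monoid}, so $SD(v)$ vanishes identically. This contradicts injectivity on the special fiber.

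The geometric generic fiber is defined over a field isomorphic to $\C$. So $SD$ is injective for one smooth complex curve. By Lemma \ref{kernel} its rank is constant on the connected moduli space of smooth pointed curves.
\end{proof}

\subsection{Comparison of dimensions}
Write $h^0(\vec\lambda)$ for the dimension of the target of $SD$. Let $[\vec\lambda]=\prod[\lambda_i]$, and let $\overline N(\vec\lambda)$ be the average of $N$ over this set. By Section \ref{sec:basic}, $\overline N(\vec\lambda)=\frac12(N(\vec\lambda)+N(\sigma_1\vec\lambda))$, where $\sigma_1$ acts at the first point. We use the same notation for $\so(n)$ at level $m$.

\begin{lemma}\label{upper}
$\sum_{\vec\mu\in[\vec\lambda]}h^0(\vec\mu)\leq2^k\,\overline N(\vec\lambda')$.
\end{lemma}

\begin{proof}
Let $U^0$ be an irreducible $G^0$-summand of $U(\vec\lambda)$. Inducing it to $G$ gives each $U(\vec\mu)$, $\vec\mu\in[\vec\lambda]$, exactly once. So the left side is the dimension of $\Hom_{G^0}(U^0,H^0(Z,\cP^m))$.

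Choose Iwahori subgroups in $G^0$. The highest weight vector of $U^0\subset\F_m$ has an affine weight in $[\vec\lambda']$, which we may call $\vec\lambda'$. It suffices to bound the space of Iwahori eigenvectors of level $m$ and weight $\vec\lambda'$ in $H^0(Z,\cP^m)$.

Use \eqref{product}, and let $\cP_\kappa$ be the restriction of $\cP$ to $\{\kappa\}\times\widehat\cM$. First consider the component $\widehat\cM^+$ of bundles that lift to $\Spin(n)$. Suppose that the line bundles underlying $\kappa$ and $\kappa'$ differ by $\eta\in J_2(C)$. The ratio $\cP_{\kappa'}\otimes\cP_\kappa^{-1}$ descends to $\cM^+_{\SO(n)}$.

On the bundles $\mathcal L\oplus\mathcal L^{-1}\oplus\cO_C^{n-2}$ with $\deg\mathcal L=0$, the line $\cP_\kappa$ is $\det R\Gamma(\mathcal L\otimes\kappa)^{-1}$, up to a fixed line. So the ratio restricts on the Jacobian to $t_\eta^*\Theta\otimes\Theta^{-1}$, with $\Theta$ a principal polarization. This bundle is torsion, and it is nontrivial if $\eta\neq0$.

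The Picard group of $\cM_{\Spin(n)}$ is infinite cyclic \cite{LS}, and the Pfaffian bundle is ample on the corresponding cover of the Jacobian. So the ratio becomes trivial on $\cM_{\Spin(n)}$. It is therefore given by a character of $J_2(C)$, which is nontrivial if $\eta\neq0$ (cf.\ \cite[Prop.\ 5.2]{BLS}).

Let $\kappa$ run over a system of representatives of the $2^{2g}$ square roots. Since $m$ is odd, the sections of the bundles $\cP_\kappa^m$ pull back to distinct $J_2(C)$-eigenspaces of sections of a single level $m$ bundle on framed spin bundles. There the Iwahori eigenvectors of weight $\vec\lambda'$ are the theta functions for parabolic $\Spin(n)$-bundles. They form a space of dimension $N(\vec\lambda')$, by Laszlo--Sorger \cite[Thm.\ 1.2]{LS}.

The set $Z_1$ is a union of $2^{k-1}$ such systems, so $\widehat\cM^+$ contributes at most $2^{k-1}N(\vec\lambda')$. The other component is the translate of $\widehat\cM^+$ by an element of $\SO_n(K_1)$ that normalizes the Iwahori subgroup and induces $\sigma$. It contributes at most $2^{k-1}N(\sigma_1\vec\lambda')$.
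\end{proof}

Let $f$ and $f'$ be the numbers of $\sigma$-fixed weights in $\vec\lambda$ and $\vec\lambda'$. By Section \ref{sec:branch}, $f+f'=|I|$. The set $[\vec\lambda]$ has $2^{k-f}$ elements, so Proposition \ref{inj} and Lemma \ref{upper} give
\begin{equation}\label{squeeze}
2^{|I|/2-f}\,\overline N(\vec\lambda)\ \leq\ 2^{-k}\sum_{\vec\mu\in[\vec\lambda]}h^0(\vec\mu)\ \leq\ \overline N(\vec\lambda').
\end{equation}
Exchanging $m$ and $n$ gives $2^{|I|/2-f'}\,\overline N(\vec\lambda')\leq\overline N(\vec\lambda)$. The two powers of $2$ are inverse to each other. So equality holds throughout \eqref{squeeze}, and $SD$ is bijective for smooth curves.

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{verlinde}]
The smooth case has just been proved, and Proposition \ref{reduction} gives the nodal case.

For the corollary, note that $U(0)$ is trivial and $U(\sigma(0))=\det$. The dimensions of conformal blocks are the same for all stable curves of genus $g$. The symmetry is then the equality in \eqref{squeeze} with $I=\emptyset$, and the formula is that of \cite[Sec.\ 4.2]{MW}.
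\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
Injectivity follows from Theorem \ref{main}. Let $\vartheta$ be a local section of the direct image. Theorem \ref{main} applies to the geometric generic fiber. Hence $\vartheta=SD(v)$ on the generic fiber, for a rational section $v$.

Suppose that $v$ has a pole of order $j>0$ along a prime divisor with local equation $t$. By flatness of the stack, $SD(t^jv)=t^j\vartheta$. This vanishes on the fibers over the divisor, which contradicts injectivity on those fibers. Since $B$ is normal, $v$ is regular. Flatness then gives $\vartheta=SD(v)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{smooth}]
For a smooth curve, $\cN_n=\bigsqcup_\kappa\cM_{\SO(n)}\times B\mu_2$. The sum of the two targets in Corollary \ref{verlinde} is then $\bigoplus_\kappa H^0(\cM_{\SO(n)},\cP_\kappa^m)$. By \cite[Thm.\ 1.1 and Sec.\ 10.2]{MW}, the sum of the two sources is dual to $\bigoplus_\kappa H^0(\cM_{\SO(m)},\cP_\kappa^n)$.

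Under uniformization, evaluation at the bundle $E$ defined by a loop $\gamma$ corresponds to the translate $\gamma\cdot1\in\cH_0\oplus\cH_{\sigma(0)}\subset\F_m$ of the vacuum. The value of $\theta(\gamma\cdot1)$ at $F$ is the Pfaffian of $E\otimes F$. So $SD$ is the direct sum of the maps $s_\kappa^*$, and each of them is bijective.
\end{proof}

\subsection{Comparison with an earlier computation}\label{sec:discrepancy}
The claim of failure in \cite{MW} rests on the vanishing of a $2\times2$ determinant. In Section 11.3 of that paper, and in its notation, one row is computed from the vector
\[
\tilde v=B^{2,0}_{2,0}(-1)\cdots B^{r,0}_{r,0}(-1)\,B^{0,0}_{1,0}(-1)\,\phi^{1,0}(-\tfrac12),
\]
which is taken to lie in the summand $\cH_0\otimes\cH_{\sigma(0)}$.

This vector has degree $m/2$, the lowest degree in that summand. If it belonged to the summand, it would be killed by $\so(m)\otimes\C[z]$. But $\tilde v$ is odd and involves only the $m$ fermions $\phi^{j,0}$. On such vectors $\so(m)\otimes\C[z]$ acts as on the level one vector module, which has no nonzero invariant. So $\tilde v$ does not lie in the required summand, and the determinant computed there is not that of the duality map.

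The case $m=n=3$, $g=1$ can be checked by hand. Let $\kappa$ be one of the three even characteristics, with theta function $\vartheta_\kappa$. On pairs of bundles of the form $\mathcal L\oplus\cO_C\oplus\mathcal L^{-1}$ the Pfaffian is $\vartheta_\kappa(u+v)\vartheta_\kappa(u-v)\vartheta_\kappa(u)\vartheta_\kappa(v)$. This kernel has rank $2$ by the addition formula. For the odd characteristic, the Pfaffian is nonzero on both products of components of opposite Stiefel--Whitney class, which again gives rank $2$. The total is $8$, and $\dim\cV_0+\dim\cV_{\sigma(0)}=7+1$.

\section{Failure of strange duality for a Gorenstein curve}

\begin{proof}[Proof of Theorem \ref{fail}]
Choose an even number $d\geq4$ of points on $\PP^1$, with coordinates $z_a$. Glue them to an elliptic $d$-fold point $x$. Its local ring $\cO_x$ consists of the tuples $(f_a)$ for which the $f_a(0)$ are all equal and $\sum f_a'(0)=0$. The resulting curve $X$ is integral and Gorenstein. Sections of $\omega_X$ have at most double poles on the branches, and any section with a double pole generates $\omega_X$ at $x$. Mark one smooth point.

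Let $F_0\in\cN_1$ be the direct image of $\cO_{\PP^1}(-1)$. We show that it is an isolated point. A sheaf $F$ in the same connected component has the same restriction to the smooth locus. So it is given by a self-dual lattice $\Lambda\subset\bigoplus\C((z_a))e_a$, where $(e_a,e_a)=dz_a$. If some $w\in\Lambda$ has a pole, then $(w,w)$ generates $\omega_X$, and $F$ is a line bundle. Otherwise $\Lambda=\bigoplus\C[[z_a]]e_a$, and $F=F_0$. There are only finitely many invertible square roots of $\omega_X$, and automorphism groups are finite. So $F_0$ is isolated.

For a skew-symmetric $d\times d$ matrix $A$, let $\Lambda_A$ be the Lagrangian spanned by the spaces $z_a\C[[z_a]]e_a$ and the vectors $u_a=e_a+\sum_bA_{ab}z_b^{-1}e_b$. For $b\neq a$ we have
\[
z_bu_a=A_{ab}e_b=A_{ab}u_b-\sum_cA_{ab}A_{bc}z_c^{-1}e_c .
\]
So $\Lambda_A$ is stable under every $z_b$, and hence under $\cO_x$, over the Artinian scheme $T$ defined by the equations $A_{ab}A_{bc}=0$ for all $a,b,c$. The monomial basis of $\C[T]$ is indexed by the partial matchings of $d$ points. Thus $\dim\C[T]\geq(d-1)!!$.

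Lemma \ref{glue} gives a map $T\to Z$. It is a monomorphism, since $W$ determines $\Lambda_A$. So $T$ is a closed subscheme of the Artinian component of $Z$ at $F_0$. The automorphism $-1$ acts trivially on $\cP$ there, because $H^0(F_0)=0$. Hence the restriction $H^0(\cN_1,\cP^m)\to\C[T]$ is surjective.

On the other hand, by Lemma \ref{glue}, the restriction to $T$ of any section in the image of $SD$ is a linear combination of the coordinates of
\[
\xi_A^{\otimes m}\in\textstyle\bigwedge(\C^d\otimes\C^m)\otimes\C[T].
\]
These span a space of dimension at most $2^{md}$. For large $d$ we have $(d-1)!!>2^{md}$, and then $SD$ is not surjective.
\end{proof}

\end{document}
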